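\documentclass[11pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\title{Oscillatory integrals related to Carleson's theorem:\\ fewnomials with variable exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\e{\mathbf{e}}
\def\E{\mathcal{E}}
\def\C{\mathcal{C}}
\def\T{\mathcal{T}}
\def\eps{\epsilon}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}

\begin{document}
\maketitle

\begin{abstract}
Guo \cite{Guo1} bounded the Carleson operator whose phase is a monomial with a fixed real exponent. We allow $d$ monomials, the linear one included, and take the supremum over the exponents as well as the coefficients. We characterise the families of exponents for which this operator is bounded on $L^p$, and find the order of its norm when the exponents stay away from zero. In particular, the polynomial Carleson theorem holds with a constant that depends on the number of monomials and not on the degree. For one monomial we find the order of the norm for every exponent. This answers Guo's question on uniform estimates, positively for odd phases and negatively for even ones.
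\end{abstract}

\section{Introduction}

A \emph{pattern} is a pair $\e=(E,O)$ of disjoint finite subsets of $\R\setminus\{0\}$, whose elements we call its exponents. Let $\Phi(\e)$ be the space of phases
\[
\phi(y)=\sum_{\alpha\in E}a_\alpha|y|^\alpha+\sum_{\beta\in O}b_\beta\sgn(y)|y|^\beta,\qquad a_\alpha,b_\beta\in\R .
\]
For a non-empty family $\E$ of patterns and a Schwartz function $f$ on $\R$, put
\begin{equation}\label{def}
\C_\E f(x):=\sup_{\e\in\E}\ \sup_{\phi\in\Phi(\e)}\left|\mathrm{p.v.}\int_\R e^{i\phi(y)}f(x-y)\frac{dy}{y}\right|.
\end{equation}
The principal value exists: either $\phi(y)=O(|y|^c)$ at the origin for some $c>0$, or one negative power dominates there and we can integrate by parts. The patterns $(\{\eps\},\emptyset)$ and $(\emptyset,\{\eps\})$ give the operators $\C_\eps^{even}$ and $\C_\eps^{odd}$ of \cite{Guo1}.

For an integer $m\ge1$ let $W_m=E$ if $m$ is odd and $W_m=O$ if $m$ is even. Thus $W_m$ consists of the exponents of those terms whose parity is opposite to that of $y^m$. Define
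\begin{align*}
\rho(\e)&:=\min_{m\ge1}\ \max\big\{\dist(1,E\cup O),\dots,\dist(m-1,E\cup O),\ \dist(m,W_m)\big\},\\
\Gamma(\e)&:=1+\log^+\frac1{\rho(\e)}+\max_{\alpha\in E,\ \beta\in O}\frac{\log^+(1/|\alpha-\beta|)}{1+|\alpha|}\ \in[1,\infty].
\end{align*}
The distance to the empty set is $\infty$, and an empty maximum is $0$. Our main result is

\begin{thm}\label{main}
Let $1<p<\infty$, let $\E$ be a family of patterns with at most $d$ exponents each, and put $\Gamma:=\sup_{\e\in\E}\Gamma(\e)$. Then $\C_\E$ is bounded on $L^p(\R)$ if and only if $\Gamma<\infty$ and there is a $\delta\in(0,1]$ such that all exponents have modulus at least $\delta$. In that case
\begin{equation}\label{mainest}
\|\C_\E\|_{p\to p}\sim_{d,p,\delta}\Gamma .
\end{equation}
The upper bound persists if the supremum in \eqref{def} also runs over all truncations $r<|y|<R$.
\end{thm}

For ordinary polynomials we have $\delta=\Gamma=1$, which gives

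\begin{cor}\label{few}
Let $\mathcal F_d$ be the set of real polynomials, of any degree, with at most $d$ monomials. For $1<p<\infty$,
\[
\left\|\sup_{P\in\mathcal F_d}\left|\mathrm{p.v.}\int_\R e^{iP(y)}f(x-y)\frac{dy}{y}\right|\right\|_p\le C_{d,p}\|f\|_p .
\]
The same holds for Laurent polynomials.
\end{cor}

\begin{rem}\label{fixed}
A single pattern gives a bounded operator exactly when $\rho(\e)>0$. This means that whenever $1,\dots,m$ are all exponents, they occur as the ordinary monomials $y,\dots,y^m$. So the phases $Ny+A|y|^3$ and $Ny+By^2+A|y|^{5/2}$ give bounded operators, while $Ny+A\sgn(y)y^2$ and $Ny+By^2+A|y|^3$ do not.
\end{rem}

We now compare this with earlier work. Linear phases are the subject of Carleson's theorem \cite{Car}. Stein and Wainger \cite{SW} treated polynomials of bounded degree without linear term. Lie \cite{Lie1} treated all polynomials of bounded degree, and Zorin-Kranich \cite{ZK} extended this to general kernels and dimensions. We use the following case of the main theorem of \cite{ZK}: the operator
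\begin{equation}\label{poly}
\mathcal P_df(x):=\sup_{\deg P\le d}\ \sup_{0<r<R}\left|\int_{r<|y|<R}e^{iP(y)}f(x-y)\frac{dy}y\right|
\end{equation}
is bounded on $L^p$ for $1<p<\infty$.

For real exponents, the main theorem of \cite{Guo1} states that $\C^{even}_\eps$ is bounded for $\eps\ne1$ and $\C^{odd}_\eps$ for $\eps\neq0$. Guo, Pierce, Roos and Yung \cite{GPRY} proved a decay estimate for two fractional monomials. Guo, Hickman, Lie and Roos \cite[Corollary 1.7]{GHLR} combined a linear term with one fixed positive exponent other than $1$ and $2$. The closest result to ours is due to Lie \cite[Section 1.1]{Lie2}. It allows any fixed finite set of exponents different from $0$ and $1$. Its constant depends on their size, on their mutual distances, and on their distances to $0$ and $1$. Guo \cite{Guo2} proved the $L^2$ case of Corollary \ref{few} for a fixed polynomial, that is, without the supremum.

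Ramos \cite{Ram} considered the phases $Ny+|y|^\alpha$, with the supremum over $N$, and obtained bounds that are uniform as $\alpha\to2$. Theorem \ref{main} contains this. The odd analogue near $\alpha=2$ is also asserted in \cite[Section 4.1]{Ram}, but it fails by the example in Subsection \ref{chain}.

Our proof follows the scheme of \cite{SW,Guo1,GHLR}: we compare with a known operator where the phase is tame, and use $TT^*$ elsewhere. There are two new ingredients, both uniform in the exponents. Lemma \ref{split} shows that a sum of powers which is small on a long interval has small even and odd parts. Lemma \ref{crucial} shows that a few derivatives of a sum of powers at one point locate its singularity, up to boundedly many choices.

\subsection{Sharp estimates for monomials}

Guo \cite[Question 1.4]{Guo1} asked whether the $L^2$ norms of $\C_\eps^{even}$ stay bounded as $\eps\to0$, and whether those of $\C^{odd}_\eps$ stay bounded as $\eps\to1$. The second question is raised again in \cite[Section 4.2]{Ram}. The answers are no and yes, respectively.

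\begin{thm}\label{mono}
For $1<p<\infty$ and every $\eps\ne0$,
\begin{align}
\|\C_\eps^{odd}\|_{p\to p}&\sim_p 1+\frac1{|\eps|},\label{odd}\\
\|\C_\eps^{even}\|_{p\to p}&\sim_p 1+\log^+\frac1{|\eps-1|}+\sqrt{\log^+\frac1{|\eps|}}.\label{even}
\end{align}
\end{thm}

The last term is caused by the supremum, since for a fixed coefficient the $L^2$ norms stay bounded as $\eps\to0$ \cite[Theorem 1.6]{Guo1}. It comes from the $\sqrt{\log N}$ growth of maximal functions of $N$ multipliers. That phenomenon was found by Christ, Grafakos, Honz\'ik and Seeger \cite{CGHS,GHS}, and we adapt their ideas.

\begin{rem}
For $d\ge2$ we do not determine the sharp dependence of \eqref{mainest} on $\delta$. Nor do we determine the growth of the constants in $d$.
\end{rem}

\subsection{Connection with the Hilbert transform along variable curves}

Each space $\Phi(\e)$ is closed under scalar multiplication. So we may apply Plancherel's theorem in $x_2$, as in the argument of Coifman and El Kohen recalled in \cite{Guo1}, and obtain

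\begin{cor}
Let $\E$, $\delta$ and $\Gamma<\infty$ be as in Theorem \ref{main}. Let $\phi_{x_1}\in\bigcup_{\e\in\E}\Phi(\e)$ depend measurably on $x_1\in\R$. Then, uniformly in $0<r<R$,
\[
\left\|\int_{r<|t|<R}f(x_1-t,x_2-\phi_{x_1}(t))\frac{dt}t\right\|_{L^2(\R^2)}\lesssim_{d,\delta}\Gamma\|f\|_{L^2(\R^2)}.
\]
\end{cor}

\medskip
\noindent{\bf Organisation of Paper:} Section \ref{s2} proves the upper bound in \eqref{mainest}, and Section \ref{s3} the lower bound. Section \ref{s4} proves Theorem \ref{mono}. The lower bounds found there for small $\eps$ also show that the exponents in Theorem \ref{main} must stay away from zero.

\medskip
\noindent{\bf Notations:} We write $X\lesssim Y$ for $X\le CY$, and $X\sim Y$ for $X\lesssim Y\lesssim X$. Unless stated otherwise, constants depend only on $d,p,\delta$ in Sections \ref{s2} and \ref{s3}, and only on $p$ in Section \ref{s4}. By $M$ and $H^*$ we denote the Hardy--Littlewood maximal operator and the maximally truncated Hilbert transform. An \emph{$n$-nomial} is a real linear combination of at most $n$ real powers $t^\gamma$ on $(0,\infty)$.

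\section{Proof of the upper bound in Theorem \ref{main}}\label{s2}

\subsection{Strategy of the proof}

We begin with some facts of a type familiar from the theory of fewnomials \cite{Kh}.

\begin{lem}\label{zeros}
\begin{enumerate}
\item[(i)] Let $\gamma_1,\dots,\gamma_n\in\R$. A non-zero real solution of $\prod_{j=1}^n(t\partial_t-\gamma_j)G=0$ on an interval in $(0,\infty)$ has at most $n-1$ zeros. This applies to $n$-nomials.
\item[(ii)] Let $G(t)=g(t)-h(t+u)$ for $t>\max(0,-u)$, where $g,h$ are $n$-nomials. For $i\ge0$ and $c\in\R$, the function $G^{(i)}-c$ vanishes identically or has $O_n(1)$ zeros.
\item[(iii)] For such $G$, and for $\lambda,Q>0$ and $i\geq1$, the set $\{|G|\le\lambda,\ |G^{(i)}|>\lambda Q^i\}$ has measure $O_{n,i}(1/Q)$.
\end{enumerate}
\end{lem}

\begin{proof}
We have $(t\partial_t-\gamma)G=t^{\gamma+1}(t^{-\gamma}G)'$. By Rolle's theorem, each such factor lowers the number of zeros by at most one. This gives (i) by induction.

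For (ii) we may assume $i=c=0$, after increasing $n$ by one. Let $L$ be a product of $n$ factors as in (i) with $Lg=0$. Then $LG$ is an $n(n+1)$-nomial in $t+u$. If $LG\equiv0$, apply (i) to $G$. Otherwise apply (i) to $LG$ and use Rolle's theorem $n$ times.

By (ii), the set in (iii) is a union of $O_n(1)$ intervals. If one of them contains $[t,t+i\ell]$, the mean value theorem for the $i$-th difference with step $\ell$ gives $\ell^i\lambda Q^i\le2^i\lambda$. Hence $\ell\le 2/Q$.
\end{proof}

For $0\le k\le d$, $0<\eta\le1/2$ and $\Lambda\ge1$ define
\[
\T_{k,\eta,\Lambda}f(x):=\sup_{\varphi,I,\pm}\left|\int_Ie^{i\varphi(t)}f(x\mp t)\frac{dt}t\right|.
\]
Here $\varphi$ runs over the $d$-nomials whose exponents have distance at least $\eta$ from $k+1$. The interval $I$ lies in some $[2^j,2^{j+1}]$, $j\in\Z$, and satisfies
\[
\Lambda\le|t^{k+1}\varphi^{(k+1)}(t)|\le2\Lambda\qquad(t\in I).
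\]
Clearly $\T_{k,\eta,\Lambda}f\lesssim Mf$. The oscillation will be exploited through

\begin{prop}\label{decay}
There are $C_1=C_1(d)$ and $\sigma=\sigma(d,p)>0$ such that
\[
\|\T_{k,\eta,\Lambda}f\|_p\lesssim_{d,p}\Lambda^{-\sigma}\|f\|_p\qquad\text{whenever }\Lambda\ge\eta^{-C_1}.
\]
\end{prop}

The two sides of the origin will be compared by means of

\begin{lem}\label{split}
Let $0<\delta\le1\le\Gamma$. Let $\Sigma_0,\Sigma_1\subset\{|\gamma|\ge\delta\}$ have at most $n$ elements in total, and assume
\begin{equation}\label{gap}
|\alpha-\beta|\ge e^{-\Gamma(1+|\alpha|)}\qquad(\alpha\in\Sigma_0,\ \beta\in\Sigma_1).
\end{equation}
Let $G(s)=\sum_{\gamma\in\Sigma_0\cup\Sigma_1}c_\gamma e^{\gamma s}$, and let $G_\nu^\pm$ be the part of this sum with $\gamma\in\Sigma_\nu$ and $\pm\gamma>0$. There is $C_0=C_0(n,\delta)$ with the following property. If $|G|\le1$ on $[a,b]$ and $a':=a+C_0\Gamma\le b':=b-C_0\Gamma$, then for $\nu=0,1$
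\[
|G_\nu^+(s)|\le\tfrac1{10}e^{-\delta(b'-s)/2}\quad(s\le b'),\qquad
|G_\nu^-(s)|\le\tfrac1{10}e^{-\delta(s-a')/2}\quad(s\ge a').
\]
\end{lem}

We postpone both proofs and deduce the upper bound in \eqref{mainest}. Fix $\e=(E,O)\in\E$, $\phi\in\Phi(\e)$ and $0<r<R$. Put $\eta=e^{-\Gamma}$, so that $\rho(\e)>\eta$. Let $k\ge0$ be the least integer with $\dist(k+1,E\cup O)>\eta$. Since $\eta<1/2$, we have $k\le d$. The inequality $\rho(\e)>\eta$ forces $\dist(m,W_m)>\eta$ for $1\le m\le k$. Therefore
\[
\Sigma_0:=E\cup\{1\le m\le k:\ m\text{ even}\},\qquad\Sigma_1:=O\cup\{1\le m\le k:\ m\text{ odd}\}
\]
satisfy \eqref{gap}. We use Lemma \ref{split} with $n=2d$.

Write $|y|=t=e^s$ with $s\in J:=[\log r,\log R]$, and set
\[
F_\pm(s):=t^{k+1}\frac{d^{k+1}}{dt^{k+1}}\big[\phi(\pm t)\big],\qquad\Omega_\pm:=\{s\in J:|F_\pm(s)|\le1\}.
\]
Then $F_\pm=F_0\pm F_1$, where $F_\nu$ is an exponential sum with exponents in $\Sigma_\nu$. We split the integral over $r<\pm y<R$ into three parts.

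\medskip
{\bf The oscillatory part.} Let $l\ge0$. By Lemma \ref{zeros}, the set $\{2^l<|F_\pm|\le2^{l+1}\}$ is a union of $O(1)$ intervals. Each has length at most $2C_0$. Indeed, otherwise Lemma \ref{split}, applied to $2^{-l-1}F_\pm$ with all exponents placed in one class and with $\Gamma=1$, would give a point of the interval with $|F_\pm|<2^l$. Hence the region $s\in J\setminus\Omega_\pm$ contributes $O(\sum_{l\ge0}\T_{k,\eta,2^l}f(x))$.

\medskip
{\bf The transitional part.} Each $\Omega_\pm$ has $O(1)$ components. If $[a,b]$ is a component of $\Omega_+$ of length at least $2C_0\Gamma$, call $[a',b']$ a \emph{core}. Let $U$ be the union of the cores. By Lemma \ref{split} we have $|F_0|+|F_1|\le1$ on $U$, so $U\subset\Omega_+\cap\Omega_-$.

The same lemma, applied to $F_-$, shows that an interval of length $4C_0\Gamma$ in $\Omega_-$ contains an interval of length $2C_0\Gamma$ in $\Omega_+$. It therefore meets $U$. Thus both sets $\Omega_\pm\setminus U$ are unions of $O(1)$ intervals of length $O(\Gamma)$. They contribute $O(\Gamma Mf(x))$.

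\medskip
{\bf The polynomial part.} Let $[a',b']\subset[a,b]$ be a core. If $k=0$, put $P=0$. Otherwise let $P$ be the polynomial with $P(0)=0$ whose derivative is the Taylor polynomial of $\phi'$ of degree $k-1$ at $e^b$. For $k\ge1$ and $e^a\le t\le e^b$, Taylor's formula gives
\[
|\phi'(t)-P'(t)|\le\int_t^{e^b}(\tau-t)^{k-1}\tau^{-k-1}\,d\tau\le\frac1t .
\]
So for every $k$ the function $G(s):=\frac d{ds}[(\phi-P)(e^s)]$ satisfies $|G|\le1$ on $[a,b]$. Moreover $\phi-P\in\Phi((\Sigma_0,\Sigma_1))$. Apply Lemma \ref{split}, and integrate $G_\nu^+$ from $-\infty$ and $G_\nu^-$ from $+\infty$. This bounds the even and the odd part of $\phi-P$ separately. Hence, for both signs,
\[
|(\phi-P)(\pm e^s)|\lesssim e^{-\delta(b'-s)/2}+e^{-\delta(s-a')/2}\qquad(a'\le s\le b').
\]
The right side is summable over dyadic scales. So on $e^{a'}<|y|<e^{b'}$ we may replace $\phi$ by $P$ at the cost of $O(Mf(x))$. What remains is at most $\mathcal P_df(x)$.

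\medskip
Altogether,
\[
\left|\int_{r<|y|<R}e^{i\phi(y)}f(x-y)\frac{dy}y\right|\lesssim\mathcal P_df(x)+\Gamma Mf(x)+\sum_{k=0}^d\sum_{l\ge0}\T_{k,\eta,2^l}f(x).
\]
The right side does not depend on $\e,\phi,r,R$. There are $O(\Gamma)$ values of $l$ with $2^l<\eta^{-C_1}$, and for these we use the bound by $Mf$. The other terms are summed by Proposition \ref{decay}. Together with the bound for \eqref{poly}, this proves the upper bound in \eqref{mainest}, truncations included.

\subsection{Proof of Lemma \ref{split}}

We need a simple estimate of Tur\'an type (compare \cite{Tur}). \emph{If $H$ is a sum of $n$ exponentials with exponents $\ge0$, and $|H|\le1$ on $[s_0-n,s_0]$, then}
\begin{equation}\label{turan}
|H(s)|\lesssim_n(1+s_0-s)^n\qquad(s\le s_0).
\end{equation}
This is trivial for $n=0$. For $n\geq1$, let $\gamma$ be one of the exponents. Then $\tilde H(s):=H(s)-e^{-\gamma}H(s+1)$ has $n-1$ terms and is bounded by $2$ on $[s_0-n,s_0-1]$. Now iterate $|H(s)|\le|H(s+1)|+|\tilde H(s)|$ and use induction on $n$.

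List $\Sigma_0\cup\Sigma_1$ in increasing order. Cut the list between two neighbours whenever they have different signs, lie in different classes $\Sigma_\nu$, or differ by more than $1$. Let $B$ be one of the resulting blocks, and $G_B$ the corresponding part of $G$. By the reflection $s\to-s$ we may assume that $B$ is positive. Put $\lambda=\min B\ge\delta$, so that $B\subset[\lambda,\lambda+n-1]$.

Below, $C$ depends only on $n,\delta$ and may change from line to line. Since $\Gamma\lambda\ge\delta$, constant factors can be absorbed into $e^{C\Gamma\lambda}$. By the cutting rule and \eqref{gap}, every exponent $\beta\notin B$ has distance at least $e^{-C\Gamma\lambda}$ from $[\min B,\max B]$. Consider
\[
P_1(z):=\prod_{\beta\notin B}\frac{z-e^\beta}{1+e^\beta}.
\]
Its coefficients are $O_n(1)$. For $\gamma\ge0$ we have
\[
\frac{|e^\gamma-e^\beta|}{1+e^\beta}\ge\frac14\min(1,|\gamma-\beta|).
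\]
So on $[e^{\min B},e^{\max B}]$ each factor of $P_1$ has modulus at least $e^{-C\Gamma\lambda}$, and its derivative is at most $1$. Hence $1/P_1$ and its first $n$ derivatives are bounded by $e^{C\Gamma\lambda}$ there.

Let $P_2$ be the polynomial of degree less than $\#B$ that interpolates $1/P_1$ at the points $e^\gamma$, $\gamma\in B$. By Newton's interpolation formula its coefficients are bounded by $e^{C\Gamma\lambda}$. If $S$ denotes the shift $SG(s)=G(s+1)$, then $G_B=(P_1P_2)(S)G$. As $\deg(P_1P_2)<n$, we obtain
\[
|G_B|\le e^{C\Gamma\lambda}\quad\text{on }[a,b-n].
\]
We may assume $C_0\ge n$. Then \eqref{turan} applies to a multiple of $e^{-\lambda(s-s_0)}G_B(s)$, with $s_0=b-n$, and gives
\[
|G_B(s)|\le e^{C\Gamma\lambda}e^{-\lambda(b-s)/2}\qquad(s\le b-n).
\]
If $C_0$ is large, the right side is at most $\frac1{10n}e^{-\delta(b'-s)/2}$ for $s\le b'$. Summing over the blocks proves the lemma. \qed

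\subsection{Proof of Proposition \ref{decay}}

Because of the bound by $Mf$, we may assume that $\Lambda$ is large in terms of $d$. By interpolation we may also assume $p=2$. In this subsection constants depend only on $d$.

\subsubsection{The kernel of $TT^*$}

By reflection it suffices to treat $f(x-t)$. Each integral in the supremum is continuous in $x$. So we can restrict the supremum to a countable set, and then, by monotone convergence, to a finite one. It thus suffices to bound
\[
Tf(x)=\int_{I_x}e^{i\varphi_x(t)}f(x-t)\frac{dt}t,\qquad I_x\subset[r_x,2r_x],\quad r_x\in2^\Z,
\]
where $(\varphi_x,I_x,r_x)$ is measurable in $x$ and takes finitely many values. With $u=x'-x$, the kernel of $TT^*$ is
\[
K(x,x')=\int_{I_x\cap(I_{x'}-u)}e^{i\varphi_x(t)-i\varphi_{x'}(t+u)}\frac{dt}{t(t+u)}.
\]
It vanishes unless $|u|\le2\max(r_x,r_{x'})$, and $|K|$ is symmetric. The $(k+1)$-st derivative of the phase is $\Lambda G$, where
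\[
G(t)=g(t)-h(t+u),\qquad g=\Lambda^{-1}\varphi_x^{(k+1)},\qquad h=\Lambda^{-1}\varphi_{x'}^{(k+1)}.
\]
Both $g$ and $h$ are $d$-nomials whose exponents have modulus at least $\eta$.

By Lemma \ref{zeros}, each set $\{|G|>\lambda\}$ splits into $O(1)$ intervals on which $G$ is monotone. The amplitude is monotone too. By van der Corput's lemma \cite[Chapter VIII, \S1.2]{St}, this set contributes
\begin{equation}\label{vdc}
O\big((\Lambda\lambda)^{-1/(k+1)}(r_xr_{x'})^{-1}\big)
\end{equation}
to $K(x,x')$.

\subsubsection{Separated scales}

Suppose $r_{x'}\ge8r_x$. On the domain of integration we have $|g(t)|\ge(2r_x)^{-k-1}$ and $|h(t+u)|\le2(8r_x)^{-k-1}$. Hence $|G|\gtrsim r_x^{-k-1}$, and \eqref{vdc} gives
\[
|K(x,x')|\lesssim\Lambda^{-1/(k+1)}r_{x'}^{-1}\mathbf 1_{|x-x'|\le2r_{x'}}.
\]
These pairs, and the symmetric ones, contribute $O(\Lambda^{-1/(k+1)}\int|f|Mf)$ to $\langle TT^*f,f\rangle$. This is acceptable.

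\subsubsection{Comparable scales}

By Schur's test it remains to show that, for some $c=c(d)>0$ and every $x$,
\begin{equation}\label{schur}
\int_{1/4\le r_{x'}/r_x\le4}|K(x,x')|\,dx'\lesssim\Lambda^{-c}.
\end{equation}
This rests on the next lemma. Put $D=d^2+3d$.

\begin{lem}\label{crucial}
There are $\kappa,N_0\geq1$, depending only on $d$, with the following property. Let $N\ge N_0$ and $v_0,\dots,v_D\in[-N,N]$, with $|v_0|\ge1/N$. Let $Z$ be the set of $w\in[1/N,N]$ for which some $d$-nomial $h$, with all exponents of modulus at least $1/N$, satisfies
\[
|h^{(i)}(w)-v_i|\le N^{-\kappa}\qquad(0\le i\le D).
\]
Then $Z$ is covered by $d$ intervals of length $2/N$.
\end{lem}

Assume this for now. Fix $x$ and rescale so that $r_x=1$. Then $t\in[1,2]$, $t+u\in[1/4,8]$, and $2^{-d-1}\le|g|\le2$ on $I_x$. Put
\[
C_1=2\kappa+2,\qquad N=\Lambda^{1/C_1},\qquad Q=(N/2)^{1/D}.
\]
Then $N\ge1/\eta$, $N$ is large, and $\Lambda^{-1/2}=N^{-\kappa-1}$. Let $Y(x')$ be the set of $t\in I_x\cap(I_{x'}-u)$ such that
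\[
|g^{(i)}(t)|\le N\quad\text{and}\quad|G^{(i)}(t)|\le N^{-\kappa}\qquad(0\le i\le D).
\]
Apply Lemma \ref{zeros}(iii) to $g$ with $\lambda=2$, and to $G$ with $\lambda=\Lambda^{-1/2}$. It shows that the part of the domain of integration where $|G|\le\Lambda^{-1/2}$ lies in $Y(x')$, up to a set of measure $O(1/Q)$. On the other part we use \eqref{vdc}. Hence
\[
|K(x,x')|\lesssim\Lambda^{-1/(2k+2)}+Q^{-1}+|Y(x')|.
\]
Now fix $t$, and let $v_i=g^{(i)}(t)$. These numbers do not depend on $x'$. If $t\in Y(x')$, then they satisfy the hypotheses of Lemma \ref{crucial}, and $t+x'-x\in Z$. So the set of such $x'$ has measure at most $2d/N$. By Fubini's theorem, $\int|Y(x')|\,dx'\lesssim1/N$. Since $|x-x'|\le8$ on the support of $K$, this proves \eqref{schur}, and with it the proposition.

\subsubsection{Proof of Lemma \ref{crucial}}

We compactify the set of exponents and then use real algebraic geometry. Put $v(z)=\sum_{i\le D}v_iz^i/i!$. For $w>0$ and $\omega=(\mu_j,\nu_j)_{j=1}^d\in(S^1)^d$, let
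\[
L_{w,\omega}:=\prod_{j=1}^d\big(\mu_j(w+z)\partial_z-\nu_j\big).
\]
Let $X_N$ be the compact set of tuples $(v,w_0,\dots,w_d,\omega_0,\dots,\omega_d)$ such that
\begin{itemize}
\item the $v_i$ are as in the lemma;
\item $w_l\in[1/N,N]$ and $w_{l+1}-w_l\ge1/N$;
\item all components $\nu_j$ of all $\omega_l$ satisfy $|\nu_j|\ge1/(2N)$.
\end{itemize}
It is non-empty for large $N$. Write $L_l=L_{w_l,\omega_l}$, and consider the polynomial
\[
\Psi:=\sum_{l=0}^d\sum_{i=0}^{D-d}\big|(L_lv)^{(i)}(0)\big|^2 .
\]

\emph{We claim that $\Psi>0$ on $X_N$.} Suppose that $\Psi=0$ at some point. Let $n_l\le d$ be the order of $L_l$. Since $v_0\neq0$, we have $n_l\ge1$. Let $h_l$ solve $L_lh_l=0$ on $(-w_l,\infty)$ and have the same first $n_l$ Taylor coefficients at $0$ as $v$. From $L_l(v-h_l)=O(z^{D-d+1})$ we get $v-h_l=O(z^{D-d+1})$. Consequently
\[
L_dh_l=L_d(h_l-h_d)=O(z^{d^2+d+1}).
\]
Use the variable $\xi=w_l+z$. The solution space $V$ of $L_l$ is invariant under $\xi\partial_\xi$. The function $L_dh_l$ lies in $V+\xi^{-1}V+\dots+\xi^{-d}V$, which is also invariant and has dimension at most $d^2+d$. So $L_dh_l$ solves a monic equation in $\xi\partial_\xi$ of order at most $d^2+d$. By its order of vanishing at $z=0$, it is identically zero. Now $h_l$ and $h_d$ solve the same equation with the same initial data. Hence $h_l=h_d$ on $(-w_l,\infty)$.

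The function $h_l$ is a linear combination of terms $\xi^\beta(\log\xi)^i$, with $\beta=\nu_j/\mu_j\ne0$. As $\xi\downarrow0$ it therefore tends to $0$ or to $\pm\infty$. For $l<d$ the function $h_d$ is continuous at $-w_l$, so $h_d(-w_l)=0$. Thus $h_d$ has $d$ zeros in $(-w_d,\infty)$, while $h_d(0)=v_0\ne0$. This contradicts Lemma \ref{zeros}(i), and the claim follows.

By the Tarski--Seidenberg theorem, $N\mapsto1/\min_{X_N}\Psi$ is a semialgebraic function of the real variable $N$. Such a function grows at most polynomially \cite[Sections 2.2 and 2.6]{BCR}. So there is $C=C(d)$ with
\begin{equation}\label{loj}
\Psi\ge N^{-C}\quad\text{on }X_N\text{, for all large }N.
\end{equation}

Suppose that $Z$ contains $d+1$ points $w_0<\dots<w_d$ with gaps at least $1/N$. Let $h$ be a $d$-nomial associated with $w_l$. Add terms with zero coefficients, if necessary, so that it has exactly $d$ exponents $\beta_j$. Define $\omega_l$ by $(\mu_j,\nu_j)=(1,\beta_j)/\sqrt{1+\beta_j^2}$. This gives a point of $X_N$, and $L_l$ annihilates $h(w_l+z)$.

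For $i\le D-d$, the number $(L_lv)^{(i)}(0)$ is a linear form in $v_0,\dots,v_D$ with coefficients $O(N^d)$. This form vanishes at $(h(w_l),\dots,h^{(D)}(w_l))$. Hence $\Psi\lesssim N^{2d-2\kappa}$, which contradicts \eqref{loj} if $\kappa$ and $N_0$ are large. So a maximal $1/N$-separated subset of $Z$ has at most $d$ points. \qed

\section{Proof of the lower bound in Theorem \ref{main}}\label{s3}

Fix a pattern $\e$ with at most $d$ exponents, all of modulus at least $\delta$. Let $\mathcal N$ be the $L^p$ norm of $\C_{\{\e\}}$. We show that $\Gamma(\e)\lesssim\mathcal N$. The phase $\phi=0$ gives $\mathcal N\ge1$.

Let $0\le\chi\le1$ be smooth, equal to $1$ on $[-2,2]$, and supported in $[-3,3]$. For $\phi\in\Phi(\e)$ and $|x|\le1$,
\[
\mathrm{p.v.}\int e^{i\phi(y)}\chi(x-y)\frac{dy}y=\int_0^1\big(e^{i\phi(t)}-e^{i\phi(-t)}\big)\frac{dt}t+O(1).
\]
The space $\Phi(\e)$ is dilation invariant, so the upper limit $1$ can be replaced by any positive number. Subtracting, we get
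\begin{equation}\label{test}
\left|\int_a^b\big(e^{i\phi(t)}-e^{i\phi(-t)}\big)\frac{dt}t\right|\lesssim_p\mathcal N\qquad(0<a<b<\infty).
\end{equation}

\subsection{Nearby exponents of opposite parity}

Let $\alpha\in E$, $\beta\in O$ and $\eta=|\alpha-\beta|$. We must show that $\log^+(1/\eta)\lesssim(1+|\alpha|)\mathcal N$. We may assume $\eta\le\delta/2$, so that $\alpha$ and $\beta$ have the same sign. After the substitution $t\to1/t$ in \eqref{test}, we may take them positive. Put
\[
\gamma=\min(\alpha,\beta),\qquad A=\gamma/\eta,\qquad a=A^{-1/\gamma},\qquad\phi(y)=A\big(|y|^\alpha-\sgn(y)|y|^\beta\big).
\]
For $0<t\le1$ we have $|\phi(t)|\le A\eta t^\gamma|\log t|\le1$. Hence
\[
\mathrm{Re}\int_a^1e^{i\phi(t)}\frac{dt}t\ge\frac{\log A}{2\gamma}.
\]
On the other side, $s\mapsto\phi(-e^s)$ has an increasing derivative, which is at least $\gamma$ for $s\ge\log a$. So $\int_a^1e^{i\phi(-t)}\,dt/t=O(1/\gamma)$. Now \eqref{test} gives $\gamma^{-1}\log(\gamma/\eta)\lesssim\mathcal N+\gamma^{-1}$. Since $\delta\le\gamma\le\alpha$, this is enough.

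\subsection{A polynomial resonance of the wrong parity}\label{chain}

Let $\rho(\e)<\eta\le1/4$. It suffices to show that $\log(1/\eta)\lesssim\mathcal N$.

Take the least $m$ for which the maximum in the definition of $\rho(\e)$ is at most $\eta$. There are exponents $\gamma_1,\dots,\gamma_m$ with $|\gamma_j-j|\le\eta$ and $\gamma_m\in W_m$. They are distinct, so $m\le d$. By minimality, $\gamma_j\notin W_j$ for $j<m$. Let $\phi_j\in\Phi(\e)$ be the monomial with exponent $\gamma_j$ and coefficient $1$. For $|y|\le1$,
\[
\phi_j(y)=y^j+O(\eta|y|^{1/2})\quad(j<m),\qquad\phi_m(y)=\sgn(y)y^m+O(\eta|y|^{1/2}).
\]
Write $(x-y)^m=x^m+\sum_{j=1}^mc_j(x)y^j$, and choose
\[
f(x)=\chi(x)e^{-ix^m/\eta},\qquad\phi=\eta^{-1}\sum_{j=1}^mc_j(x)\phi_j .
\]
For $|x|\le1$ and $0<t\le1$ we then have
\begin{align*}
e^{i\phi(t)}f(x-t)&=e^{-ix^m/\eta}+O(t^{1/2}),\\
e^{i\phi(-t)}f(x+t)&=e^{-ix^m/\eta}e^{-2it^m/\eta}+O(t^{1/2}).
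\end{align*}
The region $|y|>1$ contributes $O(1)$. So for $|x|\le1$,
\[
\C_{\{\e\}}f(x)\ge\left|\int_0^1\big(1-e^{-2it^m/\eta}\big)\frac{dt}t\right|-O(1)=\frac1m\log\frac1\eta-O(1).
\]
As $\|f\|_p\lesssim1$, the claim follows. This proves $\Gamma(\e)\lesssim\mathcal N$, including the case $\rho(\e)=0$.

\section{Proof of Theorem \ref{mono}}\label{s4}

We have $\rho((\{\eps\},\emptyset))=|\eps-1|$ and $\rho((\emptyset,\{\eps\}))\ge1/2$. So for $|\eps|\ge1/2$ the theorem follows from \eqref{mainest}. From now on $0<|\eps|\le1/2$. We may assume $A\ne0$, and we write
\[
v=|A||y|^\eps .
\]
Proposition \ref{decay} will be used with $d=1$, $k=0$ and $\eta=1/2$. The phase $\varphi(t)=\pm At^\eps$ satisfies $|t\varphi'(t)|=|\eps|v$.

\subsection{Proof of the estimate \eqref{odd}}

For the lower bound, apply \eqref{test} to $\phi(y)=\sgn(y)|y|^\eps$ on the interval where $1\le t^\eps\le2$. The left side equals $2|\eps|^{-1}\int_1^2v^{-1}\sin v\,dv$.

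For the upper bound we distinguish three regions. Where $v\le1$, we replace the exponential by $1$ and sum a geometric series. This gives $O(H^*f+|\eps|^{-1}Mf)$.

Where $v\ge1/|\eps|$, each set $\{2^l\le|\eps|v\le2^{l+1}\}$, $l\geq0$, meets $O(1/|\eps|)$ dyadic intervals. So this region gives $O(|\eps|^{-1}\sum_l\T_{0,1/2,2^l}f)$, and Proposition \ref{decay} applies.

It remains to treat $1\le v\le1/|\eps|$, and by symmetry only for $y=t>0$. Put $m(t)=t^{-1}\int_0^tf(x-s)\,ds$, and let
\[
Vf(x):=\sup_{t_0<t_1<\dots<t_n}\Big(\sum_j|m(t_{j+1})-m(t_j)|^3\Big)^{1/3}.
\]
The variational inequality for averages \cite{JKRW,JSW} states that $\|Vf\|_p\lesssim\|f\|_p$ for $1<p<\infty$.

We have $f(x-t)=m(t)+tm'(t)$. The second term contributes $\int e^{\pm iv}m'(t)\,dt$. An integration by parts bounds this by $O(|\eps|^{-1}Mf(x))$. Writing $\mu(v)=m(t)$, the first term contributes $|\eps|^{-1}\mathcal I$, where
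\[
\mathcal I=\int_1^{1/|\eps|}e^{\pm iv}\mu(v)\frac{dv}v=\frac12\int_1^{1/|\eps|}e^{\pm iv}\big(\mu(v)-\mu(v+\pi)\big)\frac{dv}v+O(Mf(x)).
\]
The second equality comes from shifting $v$ by $\pi$. Since $\int_1^\infty|\mu(v)-\mu(v+\pi)|^3dv\le\pi Vf(x)^3$, H\"older's inequality gives $|\mathcal I|\lesssim Vf(x)+Mf(x)$. This proves \eqref{odd}.

\subsection{Proof of the upper bound in \eqref{even}}

We use the following form of the martingale method of \cite{GHS}.

\begin{lem}\label{mart}
Let $g_j\in L^2(\R;\mathbb C^Q)$ be finitely many functions, with $\widehat{g_j}$ supported in $2^{j-1}\le|\xi|\le2^{j+1}$. Then
\[
\Big\|\sum_jg_j\Big\|_{L^2(\ell^\infty)}^2\lesssim\log(2+Q)\sum_j\|g_j\|_{L^2(\ell^\infty)}^2 .
\]
\end{lem}

\begin{proof}
We may assume that the $g_j$ are real. For $q=2+\log Q$, the norms of $\ell^q$ and $\ell^\infty$ on $\R^Q$ agree up to a factor $e$. The $\ell^q$ norm satisfies (see \cite{BCL})
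\[
\tfrac12\big(\|a+b\|^2+\|a-b\|^2\big)\le\|a\|^2+(q-1)\|b\|^2 .
\]
Let $\mathbb E_i$ average over dyadic intervals of length $2^{-i}$, and let $\mathbb D_i=\mathbb E_{i+1}-\mathbb E_i$. Iterating the last inequality gives
\[
\|g\|^2_{L^2(\ell^q)}\le(q-1)\sum_i\|\mathbb D_ig\|^2_{L^2(\ell^q)}.
\]
Write $g_j=\theta_j*g_j$, where $\theta_j=2^j\theta(2^j\cdot)$ and $\theta$ is a Schwartz function of mean zero. The kernel of $g\mapsto\mathbb D_i(\theta_j*g)$ is bounded by a constant times
\[
2^{j-i}\,2^j(1+2^j|x-y|)^{-2}\quad(i\ge j),\qquad 2^i\sum_z(1+2^j|y-z|)^{-2}\quad(i<j).
\]
Here $z$ runs over the endpoints and the midpoint of the dyadic interval of length $2^{-i}$ containing $x$. Schur's test gives $\|\mathbb D_ig_j\|_{L^2(\ell^q)}\lesssim2^{-|i-j|/2}\|g_j\|_{L^2(\ell^q)}$. Young's inequality on $\Z$ finishes the proof.
\end{proof}

Let $\zeta$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Then $1=\zeta(v)+\sum_{l\ge0}w_l(v)$, where
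\[
w_0(v)=\zeta(|\eps|v)-\zeta(v),\qquad w_l(v)=\zeta(2^{-l}|\eps|v)-\zeta(2^{1-l}|\eps|v)\quad(l\ge1).
\]
The function $e^{\pm iv}\zeta(v)$ is even in $y$, is bounded, and has total variation $O(1)$. So its contribution is $O(H^*f)$. Fix $l\geq0$ and put
\[
K_A(y)=e^{iA|y|^\eps}w_l(v)/y,\qquad U_lf=\sup_A|K_A*f|,\qquad N=2^l/|\eps| .
\]
The kernel $K_A$ is odd and supported where $1\le v\le2N$. It satisfies $|K_A|\lesssim|y|^{-1}$ and $|K_A'|\lesssim2^l|y|^{-2}$. We claim that, for an absolute constant $c>0$,
\begin{equation}\label{Ul}
\|U_lf\|_2\lesssim2^{-cl}\sqrt{\log(1/|\eps|)}\,\|f\|_2 .
\end{equation}

This suffices. Indeed, the kernel bounds give
\[
\int_{|y|>2|z|}\sup_A|K_A(y-z)-K_A(y)|\,dy\lesssim l+1 .
\]
By the vector-valued Calder\'on--Zygmund theorem \cite{BCP}, the $L^q$ norm of $U_l$, $1<q<\infty$, is at most $C_q$ times the sum of its $L^2$ norm and this constant. Interpolation with \eqref{Ul} gives the bound $2^{-c_pl}\sqrt{\log(1/|\eps|)}$ on $L^p$, which is summable in $l$.

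We turn to \eqref{Ul}. We have $|A\partial_AK_A|\lesssim N/|y|$, and the support of $K_A$ meets $O(N^2)$ dyadic intervals. So, at the cost of $O(N^{-1}Mf)$, we may restrict $A$ to the set $\{\pm\exp(\nu N^{-4}):\nu\in\Z\}$. For $m\in\Z$, let $\mathcal A_m$ be the part of this set where $N^m\le|A|<N^{m+1}$. It has $O(N^5)$ elements.

Take an even smooth $\psi$, supported in $1/2\le|y|\le2$, with $\sum_j\psi(2^{-j}y)=1$ for $y\ne0$. Put $K_{A,j}=K_A\psi(2^{-j}\cdot)$ and $\widehat{f_j}=\psi(2^{-j}\cdot)\hat f$. For $A\in\mathcal A_m$ we have $K_{A,j}=0$ unless $j$ lies in
\[
J_m:=\{j\in\Z:\ N^{-m-1}/2\le2^{j\eps}\le4N^{1-m}\}.
\]
These sets are finite, and they have bounded overlap because $N\ge2$. Next, for $n\in\Z$,
\begin{equation}\label{single}
\big\|\sup_A|K_{A,j}*f_{n-j}|\big\|_2\lesssim b_n\|f_{n-j}\|_2,\qquad b_n:=\min(2^n,2^{l-n},2^{-\sigma l}),
\end{equation}
with $\sigma=\sigma(1,2)$ from Proposition \ref{decay}. The three bounds are obtained as follows.
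\begin{itemize}
\item Since $K_{A,j}$ has mean zero, $|K_{A,j}*g|\lesssim2^jM(g')$. This gives $2^n$.
\item The bound for $K_A'$ yields $|K_{A,j}*g'|\lesssim2^{l-j}Mg$. This gives $2^{l-n}$.
\item For $l\ge1$, the amplitude $w_l(v)\psi(2^{-j}y)$ has total variation $O(1)$ and is supported where $2^{l-1}\le|\eps|v\le2^{l+1}$. An integration by parts gives $|K_{A,j}*g|\lesssim\T_{0,1/2,2^{l-1}}g+\T_{0,1/2,2^l}g$, and hence $2^{-\sigma l}$. For $l=0$ we use $Mg$.
\end{itemize}
Lemma \ref{mart} and \eqref{single} now imply
\[
\big\|\max_{A\in\mathcal A_m}|K_A*f|\big\|_2\lesssim\sqrt{\log N}\sum_nb_n\Big(\sum_{j\in J_m}\|f_{n-j}\|_2^2\Big)^{1/2}.
\]
Take the $\ell^2$ norm in $m$, and use Minkowski's inequality and the bounded overlap. The result is $O(\sqrt{\log N}\sum_nb_n\|f\|_2)$. Since $\sum_nb_n\lesssim(l+1)2^{-\sigma l}$ and $\log N\lesssim(l+1)\log(1/|\eps|)$, we obtain \eqref{Ul}.

\subsection{Proof of the lower bound in \eqref{even}}

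As in \cite{CGHS}, we use the supremum to align the terms of a lacunary sum. For $\xi>0$ and $B=A\xi^{-\eps}$, the multiplier of $\mathrm{p.v.}\,e^{iA|y|^\eps}/y$ is
\begin{equation}\label{mult}
m_A(\xi)=-2ie^{iB}\int_0^\infty e^{iB(t^\eps-1)}\frac{\sin t}t\,dt=-i\pi e^{iB}+O(|B\eps|).
\end{equation}
To see the error term on $(0,1)$, use $|t^\eps-1|\le|\eps|t^{-1/2}|\log t|$. On $(1,\infty)$, integrate by parts. There $e^{iB(t^\eps-1)}-1$ vanishes at $t=1$ and has derivative $O(|B\eps|t^{-1/2})$, while $\int_t^\infty s^{-1}\sin s\,ds=O(1/t)$.

Let $c_0>0$ be a small absolute constant, and let $n$ be the largest integer with $10^n|\eps|\le c_0$. The norm is at least $1$, so we may assume $n\ge1$. Define $\xi_1,\dots,\xi_n>0$ by $\xi_j^{-\eps}=1+10^{-j}$. This sequence is monotone, and
\[
|\log(\xi_j/\xi_{j+1})|\ge\frac{10^{-j}}{2|\eps|}\ge\frac1{2c_0}.
\]
So it is lacunary. By \eqref{mult}, if $c_0$ is small and then $h>0$ is small enough,
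\[
\big|m_A(\xi)+i\pi e^{iA}e^{iA10^{-j}}\big|\le\tfrac12\qquad\text{for }|\xi-\xi_j|\le h,\quad 0\le A\le7\cdot10^n .
\]
We also take $h\le\min_j\xi_j/10$. Let $\vartheta$ have a smooth, even, non-negative Fourier transform supported in $[-1,1]$, with $\vartheta(0)=1$. Then $\vartheta\ge1/2$ on $[-1,1]$. Put
\[
f(x)=\vartheta(hx)\sum_{j=1}^ne^{i\xi_jx}.
\]
The Littlewood--Paley inequality gives $\|f\|_p\lesssim\sqrt n\,h^{-1/p}$.

Fix $x$ with $|x|\le1/h$. Choose $a_n,a_{n-1},\dots,a_1\in[0,2\pi)$, in this order, so that
\[
\xi_jx+\sum_{i\ge j}a_i10^{i-j}\in2\pi\Z\qquad(1\le j\le n).
\]
Then $A=\sum_ia_i10^i$ lies in $[0,7\cdot10^n]$. Each number $\xi_jx+A10^{-j}$ is within $2\pi/9$ of $2\pi\Z$, so its cosine exceeds $3/4$. Therefore
\[
\C_\eps^{even}f(x)\ge\pi\vartheta(hx)\Big|\sum_{j=1}^ne^{i(\xi_jx+A10^{-j})}\Big|-\frac n2\ge\Big(\frac{3\pi}8-\frac12\Big)n\geq\frac n2 .
\]
It follows that $\|\C_\eps^{even}\|_{p\to p}\gtrsim\sqrt n\sim\sqrt{\log(1/|\eps|)}$. This proves Theorem \ref{mono}.

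Finally, if a pattern of $\E$ has the exponent $\eps$, then $\C_\E$ dominates $\C_\eps^{even}$ or $\C_\eps^{odd}$. So $\C_\E$ is unbounded when the exponents accumulate at $0$. This completes the proof of Theorem \ref{main}. \qed

\end{document}
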